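# Free energy, zeros and phase diagram of β-ensembles with complex polynomial potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every β > 0 and almost every complex polynomial potential, we prove that the partition function of the β-ensemble grows at exactly the rate given by the max-min energy, whatever the number of cuts. A local version holds at every potential, including critical ones. We deduce the limiting distribution of the zeros of the partition function: they fill the multi-cut phases with an explicit density. We also prove that the free energy is C² and that singular potentials have measure zero. The main tool is an exact formula pairing the ensemble with a dual ensemble at inverse temperature −β.

## 1. Introduction

### 1.1 Setting

Fix $d\ge2$, $\beta=2\theta>0$, and two distinct $d$-th roots of unity $\omega_\pm$. Let
$$V_t(z)=\frac{z^d}{d}+\sum_{j=1}^{d-1}\frac{t_jz^j}{j},\qquad t\in\mathbb C^{d-1}.$$
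We identify $v\in\mathbb C^{d-1}$ with the polynomial $V_{t+v}-V_t$.

A *standard contour* $\Gamma$ is a smooth embedding $x:\mathbb R\to\mathbb C$ with $x(s)=|s|\omega_\pm$ for $\pm s$ large. For $x=x(s)$ and $x'=x(s')$ with $s>s'$, let $[x,x']^\beta=[x',x]^\beta$ be the continuous branch of $(x-x')^\beta$, normalised by a fixed choice of $\arg\omega_+$. Put
$$\Phi(x)=\prod_{i<j}[x_i,x_j]^\beta\prod_{i=1}^Ne^{-N\theta V_t(x_i)},\qquad Z_N(t)=\int_{\Gamma^N}\Phi(x)\,dx .$$
The function $Z_N$ is entire and does not depend on $\Gamma$ (Lemma 2.1). For $\Gamma=\mathbb R$ the interaction is the usual $\prod|x_i-x_j|^\beta$, and $\beta=2$ gives the complex matrix model of [BBGMT].

Write $U^\nu(z)=\int\log\frac1{|z-x|}d\nu(x)$ and $\mathcal E(\nu)=\int U^\nu d\nu$. An *admissible contour* is a simple curve, made of finitely many $C^1$ arcs, whose ends go to infinity in closed subsectors of $|\arg(z/\omega_\pm)|<\pi/(2d)$. The max-min energy is
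$$E(t)=\sup_{\Gamma\text{ admissible}}\ \min_{\nu\in \mathrm{Prob}(\Gamma)}I_t(\nu),\qquad I_t(\nu)=\mathcal E(\nu)+\int\operatorname{Re}V_t\,d\nu .$$

We use the main theorem of Kuijlaars and Silva [KS], in the form recalled in [BBGMT, §2.2].

**Theorem (Kuijlaars–Silva).** The supremum is attained on some contour $\Gamma_0$. The corresponding minimiser $\mu=\mu_t$ is unique, has compact support $J\subset\Gamma_0$, and has the following properties.

- For some constant $\ell$, the function $\phi=U^\mu+\frac12\operatorname{Re}V_t-\ell$ vanishes on $J$ and is nonnegative on $\Gamma_0$.
- The square of $\sqrt{Q_t}(z):=\frac12V_t'(z)-\int\frac{d\mu(x)}{z-x}$ is a polynomial $Q_t$.
- $J$ is a finite union of trajectories of $-Q_t\,dz^2$ joining zeros of $Q_t$, and $d\mu=\frac1\pi|Q_t|^{1/2}|dz|$.

Let $q(t)$ be the number of components (*cuts*) of $J$. Let $R_t$ be the monic polynomial whose roots are their $2q$ endpoints. We call $t$ *regular* if all zeros of $Q_t$ on $J$ are simple and $\Gamma_0$ can be chosen with $\phi>0$ on $\Gamma_0\setminus J$. Otherwise $t$ is *singular*.

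### 1.2 What was known

The triangle inequality gives $\limsup N^{-2}\log|Z_N|\le-\theta E$. The difficulty is the lower bound, because the integrand oscillates. For real potentials on $\mathbb R$ this difficulty is absent, and full expansions are known in the regular case [BG].

For complex potentials, the best general result is due to Guionnet, Kozlowski and Little [GKL]. They prove an all-order expansion when $\beta$ is an even integer and $t$ is **regular with one cut**. For $\beta=2$, the cubic and even quartic families have been analysed by Riemann–Hilbert methods [BDY, BBDY1, BGM]. The general multi-cut picture, including the zeros of $Z_N$, has been predicted in physics [D, BDE, KRSST].

On the phase diagram, Bertola [Be] developed the deformation theory of the curves $y^2=Q_t$. Bertola, Bleher, Gharakhloo, McLaughlin and Tovbis [BBGMT] proved that regularity is an open condition. That singular potentials have measure zero is stated as expected in [GKL, §1]. For real potentials, genericity is due to Kuijlaars and McLaughlin [KM], and phase transitions are studied in [MOR].

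### 1.3 Results

**Theorem 1 (free energy).** Let $\beta>0$.

**(a)** For every $t$ and every $r>0$,
$$\max_{|s-t|\le r/N}\log|Z_N(s)|=-\theta N^2E(t)+O(N\log N).$$

**(b)** For Lebesgue-almost every $t$,
$$\log|Z_N(t)|=-\theta N^2E(t)+O(N\log^2N).$$
Moreover, $(\theta N^2)^{-1}\log|Z_N|\to-E$ in $L^1_{\rm loc}(\mathbb C^{d-1})$.

**(c)** For all polynomials $f_1,\dots,f_m$, locally in measure in $t$,
$$\frac1{Z_N}\int_{\Gamma^N}\prod_{k=1}^m\Big(\frac1N\sum_if_k(x_i)\Big)\Phi\,dx\ \longrightarrow\ \prod_{k=1}^m\int f_k\,d\mu_t .$$

**Theorem 2 (phase diagram).**

**(a)** The singular set has Hausdorff dimension at most $2d-3$. In particular it has measure zero in $\mathbb C^{d-1}$.

**(b)** On all of $\mathbb C^{d-1}$, $E$ is $C^2$ and $t\mapsto Q_t$ is $C^1$. Thus there are no phase transitions of first or second order.

**(c)** Let $g_1,\dots,g_{q-1}$ be an orthonormal basis of $\{P/\sqrt{R_t}:\deg P\le q-2\}$ for the norm $\|g\|^2=\frac1\pi\int_{\mathbb C}|g|^2dA$. For every $t$ and $v$,
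$$-\Delta_sE(t+sv)\big|_{s=0}=\sum_{k=1}^{q-1}\Big|\frac1{2\pi i}\oint v\,g_k\,dz\Big|^2, \tag{1.1}$$
where $s\in\mathbb C$ and the integral is over a large circle. This Hermitian form in $v$ has rank exactly $q(t)-1$.

**Corollary 3 (zeros).** The zero divisors satisfy $(\theta N^2)^{-1}[Z_N=0]\to-\frac i\pi\partial\bar\partial E$ as currents. The limit has continuous coefficients, given by (1.1), and vanishes at $t$ exactly when $q(t)=1$. On a dense $G_\delta$ subset of the open set $\{q\ge2\}$ one has $\liminf N^{-2}\log|Z_N|=-\infty$.

So "almost every" in Theorem 1(b) cannot be replaced by "every".

As an example, take $d=3$ and $\beta=2$. A translation removes $t_2$, and $Z_N$ becomes a rescaled Airy tau function of Painlevé II [BBDY2]. Its zeros in the $t_1$-plane fill the two-cut region with asymptotic density $N^2/\big(2\int_{\mathbb C}|R_t|^{-1}dA\big)$.

Theorem 1 gives the leading order of $|Z_N|$. In the one-cut regular case with even $\beta$, the expansion of [GKL] remains much more precise.

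### 1.4 Method

We prove an identity
$$\iint K(x,y)\,\Phi(x)\,\Phi(y)^{-1}\,dx\,dy=\pm N!\,(2\pi i)^N,$$
where $K$ is an explicit polynomial and each $y_j$ runs over a curve crossing $\Gamma$. We choose these curves orthogonal to $J$, and show that $|\Phi(y)|^{-1}\le e^{\theta N^2E+O(N)}$ on them. Some moment of $\Phi$ of degree $O(N)$ must then be large. The loop equations convert that moment into derivatives of $Z_N$.

The identity is an explicit twisted period relation in the sense of Cho and Matsumoto [CM]; compare [T]. The kernel was suggested by the Shapovalov form of the Gaudin model [SV, Sk], but our proof is direct. The bound on the dual curves uses the length–area method for quadratic differentials [St]. The reduction of moments is as in [Ey], and the pluripotential view of zeros as in [BLR]. Theorem 2(a) is a dimension count in period coordinates, close in spirit to [Be].

Constants $C,c>0$ may depend on $d,\beta,t,r$, but never on $N\ge2$.

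## 2. Preliminaries

**Lemma 2.1.** $Z_N$ does not depend on the standard contour.

*Proof.* We have $[x(s),x(s')]^\beta=|s-s'|^\beta e^{\beta\Lambda(s,s')}$, where $\Lambda$ is a smooth bounded logarithm of the difference quotient of $x$. Any two standard contours are joined by a compactly supported smooth isotopy $x_u$. If $\beta>1$, the $u$-derivative of $\Phi\prod_k x_u'(s_k)$ is
$$\sum_i\partial_{s_i}\Big(\Phi\,\partial_ux_u(s_i)\prod_{k\ne i}x_u'(s_k)\Big),$$
which integrates to zero. The general case follows by analytic continuation in the exponent of $[x_i,x_j]$, keeping the exponential weight fixed. ∎

Integrating $\phi=0$ against $\mu$ gives
$$E=2\ell-\mathcal E(\mu).\tag{2.1}$$
Off $J$ we have $2\partial_z\phi=\sqrt Q$, so $|\nabla\phi|=|Q|^{1/2}$. We call $|Q|^{1/2}|dz|$ the *flat metric*. Recall also that a compactly supported signed measure $\nu$ of mass zero and finite energy satisfies
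$$\mathcal E(\nu)=\frac1{2\pi}\int|\nabla U^\nu|^2dA\ge0.\tag{2.2}$$

**Lemma 2.2.** The potential $U^\mu$ is Lipschitz on $\mathbb C$. For $\rho\ge\rho_0$ there is an admissible contour $\Gamma_1\subset\{\phi\ge0\}$ whose part in $|z|>\rho$ consists of the two radial rays in the directions $\omega_\pm$. The Lipschitz constant and $\rho_0$ are locally uniform in $t$.

*Proof.* The definition of $\sqrt Q$ and Fubini's theorem bound $\int_{|z|<1}|Q|^{1/2}dA$ locally uniformly in $t$. Hence the coefficients and zeros of $Q$ are locally bounded. So is $J$, since it has flat length $\pi$ and its arcs end at zeros.

It follows that $|\nabla U^\mu|=|\sqrt Q-V'/2|$ is bounded. It also follows that
$$\phi=\tfrac1{2d}\operatorname{Re}z^d+O(|z|^{d-1}),\tag{2.3}$$
with the corresponding estimate for the gradient.

For large $\rho$, the set $\{\phi\ge0,\ |z|\ge\rho\}$ therefore has $d$ components, one for each $d$-th root of unity. Each meets $|z|=\rho$ in an arc.

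Follow $\Gamma_0$ from its last point in the component of $\omega_-$ until it reaches the component of $\omega_+$. Whenever it meets another component, move along the circular arc to the last point of $\Gamma_0$ in that component. Finally, attach the two rays by circular arcs. ∎

**Lemma 2.3.** Locally uniformly in $t$, for $|v|\le1$,
$$E(t+v)\ge E(t)+\operatorname{Re}\int v\,d\mu_t-C|v|^2.\tag{2.4}$$
Consequently $E+C|t|^2$ is locally convex, and $E$ is locally Lipschitz.

*Proof.* Let $\nu$ minimise $I_{t+v}$ on $\Gamma_1$. By (2.1),
$$E(t+v)\ge I_{t+v}(\nu)=E(t)+\mathcal E(\nu-\mu)+\int(2\phi+\operatorname{Re}v)\,d\nu .$$
Let $0\le\chi\le1$ be a smooth cutoff equal to $1$ on $|z|\le\rho$. For large $\rho$, (2.3) gives $2\phi+(1-\chi)\operatorname{Re}v\ge0$ on $\Gamma_1$. By (2.2) and Cauchy–Schwarz,
$$\Big|\int\chi\operatorname{Re}v\,d(\nu-\mu)\Big|\le C|v|\,\mathcal E(\nu-\mu)^{1/2}.$$
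Completing the square gives (2.4). ∎

Near a point of $J$ where $Q\ne0$, take a coordinate $\zeta=\xi+i\eta$ with $d\zeta^2=-Q\,dz^2$ and $J=\{\eta=0\}$. On each side of $J$ we have $\phi=\pm\eta$. Since $\Delta\phi=-2\pi\mu$,
$$\phi=-|\eta|,\qquad d\mu=d\xi/\pi.\tag{2.5}$$
In particular $\sqrt Q$ changes sign across $J$. Since $J$ lies on a simple curve, the zeros of $Q$ of odd order are exactly the endpoints of the cuts.

**Lemma 2.4.** After removing finitely many points, $J$ is a union of open arcs $J_1,\dots,J_L$ with the following property. The inverse of the coordinate $\zeta$ along $J_l$ extends to a univalent map $\Psi_l$ of the strip $\{0<\xi<\pi\mu(J_l)\}$, with $\phi\circ\Psi_l=-|\eta|$. The images are disjoint, and on them $\operatorname{Re}z^d\le-c|z|^d$ for large $|z|$.

*Proof.* A curve $\xi=\text{const}$ leaving $J$ is a line of steepest descent of $\phi$, along which $\phi$ decreases at unit flat speed. It stays in $\{\phi<0\}$, where $\phi$ is harmonic. The flat metric is complete at infinity, so the curve continues for all time unless it hits a zero of $Q$.

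Only finitely many such curves hit zeros. Remove their starting points, and the zeros of $Q$, from $J$. Continuation along the remaining curves defines the maps $\Psi_l$. Steepest ascent from an image point recovers the starting point on $J$ and the side. This gives injectivity and disjointness.

Finally, $|\eta|$ is the flat length of a path from $J$ to $z=\Psi_l(\zeta)$. Hence $-\phi(z)=|\eta|\ge c|z|^d-C$, and (2.3) gives the last claim. ∎

## 3. The upper bound

Write $|\Phi|=e^{-\theta H}$, where
$$H(x)=\sum_{i\ne j}\log\frac1{|x_i-x_j|}+N\sum_i\operatorname{Re}V_t(x_i).$$
Let $\sigma$ be the sum of the uniform probability measures on the circles $|z-x_i|=1/N$. By superharmonicity,
$$\mathcal E(\sigma)\le\sum_{i\ne j}\log\frac1{|x_i-x_j|}+N\log N.$$
Expand $\mathcal E(\sigma-N\mu)\ge0$, and use (2.1) and the Lipschitz bound on $U^\mu$. This gives
$$H(x)\ge N^2E+2N\sum_i\phi(x_i)-CN\log N .$$

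Choose a standard contour $\Gamma$ within distance $1/N$ of $\Gamma_1$, equal to it outside a fixed disc, and of bounded length inside that disc. To obtain it, inscribe a fine polygon, erase loops and round the corners. On $\Gamma$ we have $N\phi\ge-C$, and $\phi\ge c|x|^d$ on its tails. So for $|s-t|\le r/N$,
$$|Z_N(s)|\le e^{-\theta N^2E(t)+CN\log N}\Big(\int_\Gamma e^{-2\theta N\phi(x)+C(1+|x|^{d-1})}|dx|\Big)^N .$$
The last integral is bounded in $N$. This proves the upper bound in Theorem 1(a).

## 4. The reciprocity formula

Consider variables of two types, $x_i$ and $y_j$. A set $B$ of variables is *balanced* if it contains the same number $m$ of each type. For $m\ge1$ and a function $w$, put
$$c_B=c_m=\theta^{m-1}m!\,(m-1)!,\qquad w[B]=\sum_{z\in B}\frac{w(z)}{\prod_{z'\in B\setminus z}(z-z')}.$$
Thus $w[B]$ is a divided difference. It is a polynomial if $w$ is, and it equals $\prod_{z\in B}(a-z)^{-1}$ if $w(z)=(a-z)^{-1}$.

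For a balanced set $A$ define
$$K^w(A)=\sum_{\mathcal P}\prod_{B\in\mathcal P}c_B\,w[B],\qquad K^w(\emptyset)=1,$$
where $\mathcal P$ runs over the partitions of $A$ into balanced blocks.

A *dual system* for a standard contour $\Gamma$ is a family of disjoint, simple, piecewise smooth curves $\gamma_1,\dots,\gamma_N$ such that:

- outside a disc they consist of $2N$ radial rays on which $\operatorname{Re}z^d<0$;
- $\gamma_j$ meets $\Gamma$ at exactly one point $e_j$, where it is smooth and transversal to $\Gamma$.

On $\gamma=\gamma_1\times\dots\times\gamma_N$, define $\Phi(y)$ by continuation from $(e_1,\dots,e_N)\in\Gamma^N$.

**Theorem 4.1.** Let $W=N\theta V_t$. For every dual system,
$$\int_{\Gamma^N}\int_\gamma K^{W'}(x,y)\,\frac{\Phi(x)}{\Phi(y)}\,dy\,dx=\pm N!\,(2\pi i)^N .$$

The proof needs two algebraic lemmas.

**Lemma 4.2.** If $\tilde w(z)=w(z)+2\theta/(e-z)$, then
$$K^{\tilde w}(A)=\sum_{B\subset A}\frac{c_{|B|/2+1}\,K^w(A\setminus B)}{\prod_{z\in B}(e-z)},$$
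where the sum is over balanced subsets, including the empty set.

*Proof.* Expand each factor of $K^{\tilde w}$ by linearity. Let $B$ be the union of the blocks in which the pole term is chosen, and write $|B|=2m$. The coefficient of $K^w(A\setminus B)/\prod_{z\in B}(e-z)$ is the sum of $\prod 2\theta c_{B'}$ over partitions of $B$ into balanced blocks $B'$. By the exponential formula, this is $m!^2$ times the coefficient of $u^m$ in
$$\exp\Big(\sum_{k\ge1}\frac{2\theta c_ku^k}{k!^2}\Big)=(1-\theta u)^{-2}.$$
That number is $m!^2(m+1)\theta^m=c_{m+1}$. ∎

Put $\epsilon_z=-1$ for $x$-variables and $\epsilon_z=1$ for $y$-variables. For disjoint sets $B,B'$ put
$$S(B,B')=\sum_{x_i\in B,\ x_k\in B'}\frac1{x_i-x_k}-\sum_{y_j\in B,\ y_l\in B'}\frac1{y_j-y_l}.$$

**Lemma 4.3.** Let $A$ be balanced and let $b\in A$ be a $y$-variable. Then, summing over balanced $B$,
$$K^w(A)=\sum_{b\in B\subset A}c_B\,\frac{\sum_{z\in B}\epsilon_zw(z)+2\theta S(B,A\setminus B)}{\prod_{z\in B\setminus b}(b-z)}\,K^w(A\setminus B).$$

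*Proof.* On the right, expand $K^w(A\setminus B)$ over partitions, and write $S(B,A\setminus B)$ as the sum of $S(B,B')$ over their blocks $B'$. Group these terms by $B\cup B'$, and group the remaining terms by $B$. On the left, group the terms by the block containing $b$.

It then suffices to prove, for each balanced $A\ni b$ with $|A|=2n$, that
$$c_nw[A]-\frac{c_n\sum_{z\in A}\epsilon_zw(z)}{\prod_{z\in A\setminus b}(b-z)}
=2\theta\sum_{\substack{A=B\sqcup B'\\ b\in B,\ B'\neq\emptyset}}\frac{c_Bc_{B'}\,S(B,B')\,w[B']}{\prod_{z\in B\setminus b}(b-z)}.\tag{4.1}$$
This identity is linear in the values of $w$, so we may take $w(z)=1/(a-z)$ with $a$ generic.

Put $a_z=1/(a-z)$ and $b_z=1/(b-z)$. Then
$$(a-b)\,a_zb_z=b_z-a_z,\qquad (a-b)\,\frac{b_za_{z'}-b_{z'}a_z}{z-z'}=(b_z-a_z)(b_{z'}-a_{z'}).\tag{4.2}$$
Consider products having one factor, $a_z$ or $b_z$, for each $z\in A\setminus b$. Let $M_{k,l}$ be the sum of those in which exactly $k$ of the $x$-variables and $l$ of the $y$-variables carry $a_z$. Put $T_l=M_{l+1,l}-M_{l,l+1}$.

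Multiply (4.1) by $a-b$. By the first identity in (4.2), the left side becomes $c_n(T_{n-1}-T_0)$.

On the right, fix $|B'|=2l$ and omit the factor $2\theta c_{n-l}c_l$. For a term $1/(z-z')$ of $S$ with $z\neq b$, combine the two splittings that differ by exchanging $z$ and $z'$, and use the second identity in (4.2). For $z=b$, use the first identity. Counting how often each product occurs gives these contributions:

- pairs of $x$-variables: $\binom{n-l+1}2M_{l-1,l}-l(n-l)M_{l,l}+\binom{l+1}2M_{l+1,l}$;
- pairs of $y$-variables other than $b$: $\binom{n-l}2M_{l,l-1}-l(n-l-1)M_{l,l}+\binom{l+1}2M_{l,l+1}$;
- pairs containing $b$: $(n-l)M_{l,l-1}-lM_{l,l}$.

The first contribution minus the other two is $\binom{l+1}2T_l-\binom{n-l+1}2T_{l-1}$. Since $c_{m+1}=2\theta\binom{m+1}2c_m$, the right side becomes
$$\sum_{l=1}^{n-1}\big(c_{n-l}c_{l+1}T_l-c_{n-l+1}c_lT_{l-1}\big)=c_n(T_{n-1}-T_0).\qquad∎$$

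*Proof of Theorem 4.1.* Freeze $W$, and let $\theta$ vary in $K$ and in the interaction. The differences $y_i-y_j$ are bounded away from zero, and all arguments of differences are bounded. The integral is therefore holomorphic in $\operatorname{Re}\theta>0$, and we may assume that $\theta$ is real and large.

For $0\le n\le N$, let $A_n=\{x_1,\dots,x_n,y_1,\dots,y_n\}$ and
$$w_n(z)=W'(z)+\sum_{j>n}\frac{2\theta}{e_j-z},\qquad G_n=\frac{\Phi(x_1,\dots,x_n,e_{n+1},\dots,e_N)}{\Phi(y_1,\dots,y_n,e_{n+1},\dots,e_N)}.$$
Let $\mathcal I_n$ be the integral of $K^{w_n}(A_n)G_n$ over $\Gamma^n\times\gamma_1\times\dots\times\gamma_n$. Since $\mathcal I_0=1$, it suffices to show that $\mathcal I_n=\pm2\pi i\,n\,\mathcal I_{n-1}$.

Let $D_B=\sum_{z\in B}\partial_z$. This operator annihilates differences of variables in $B$, and
$$D_B\log G_n=\sum_{z\in B}\epsilon_zw_n(z)+2\theta S(B,A_n\setminus B).$$
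Apply Lemma 4.3 with $b=y_n$, and expand $\prod_{x_i\in B}(y_n-x_i)^{-1}$ in partial fractions. We obtain
$$K^{w_n}(A_n)\,G_n=\sum_{i=1}^n\ \sum_{B\ni x_i,y_n}\frac{D_Bf_{B,i}}{y_n-x_i},$$
where
$$f_{B,i}=\frac{c_B\,G_n\,K^{w_n}(A_n\setminus B)}{\prod_{x_k\in B,\,k\ne i}(x_i-x_k)\ \prod_{y_l\in B,\,l\ne n}(y_n-y_l)} .$$
Since $\theta$ is large, the zeros of $G_n$ absorb all the poles of $f=f_{B,i}$. Thus $f$ and its first derivatives are continuous and rapidly decreasing. By transversality, $1/(y_n-x_i)$ is locally integrable on $\Gamma\times\gamma_n$.

By Fubini's theorem, the derivatives in variables other than $x_i$ and $y_n$ integrate to zero. For the remaining two, write $x=x_i$ and $y=y_n$, and note that
$$\frac{(\partial_x+\partial_y)f}{y-x}\,dx\wedge dy=d\Big(f\,\frac{d(y-x)}{y-x}\Big).$$
On $\Gamma\times\gamma_n$, the map $y-x$ vanishes only at $(e_n,e_n)$, and it is a local diffeomorphism there. By Stokes' theorem the integral is $\pm2\pi i\,f|_{x_i=y_n=e_n}$. The sign depends only on the orientation of the crossing.

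At $x_i=y_n=e_n$, the symmetry of $\Phi$ on $\Gamma^N$ turns $G_n$ into $G_{n-1}$ in the remaining variables. By Lemma 4.2, the sum of the $f_{B,i}$ over $B$ then equals $K^{w_{n-1}}G_{n-1}$. So each of the $n$ values of $i$ contributes the same amount, $\pm2\pi i\,\mathcal I_{n-1}$. ∎

## 5. The dual contours

**Proposition 5.1.** For every $t$ and $N$ there are a standard contour and a dual system such that
$$\int_\gamma|\Phi(y)|^{-1}\prod_j(1+|y_j|)^d\,|dy|\le e^{\theta N^2E(t)+CN\log N}.$$

*Proof.* **Step 1: construction.** Put $M=N+L$ and $\delta=\pi/M$. Since $\sum_l\lfloor M\mu(J_l)\rfloor\ge N$, the strips of Lemma 2.4 contain $N$ disjoint vertical substrips of width $\delta$. Let $\Sigma_1,\dots,\Sigma_N$ be their images.

Fix a large $\rho$, independent of $N$. Follow the midline of $\Sigma_j$ from $J$ in both directions until it first reaches $|z|=\rho$, and then continue radially. Call the resulting curve $\gamma_j$. By Lemma 2.4, on the radial parts we have
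$$\operatorname{Re}z^d\le-c|z|^d,\qquad\phi<0,\qquad\frac{\partial}{\partial|z|}\operatorname{Re}V\le-c|z|^{d-1}.\tag{5.1}$$

The curves $\gamma_j$ are disjoint. Since $\phi\ge0$ on $\Gamma_0$, each of them meets $\Gamma_0$ exactly once, and crosses it there. Each therefore separates the two directions $\omega_\pm$ at infinity, and together they cut the plane into $N+1$ consecutive regions. So some standard contour crosses each $\gamma_j$ exactly once, transversally, at its point on $J$.

**Step 2: the energy bound in the disc.** We claim that
$$H(y)\le N^2E+CN\qquad\text{for }y\in\gamma\text{ with all }|y_j|\le\rho.\tag{5.2}$$

Let $\zeta_j=\xi_j+i\eta_j$ be the flat coordinate of $y_j$, so that $\phi(y_j)=-|\eta_j|$. Let $\sigma_j$ be the image of the uniform probability measure on $|\zeta-\zeta_j|=\delta/4$. Let $\tau_j=M\mu|_{\Sigma_j}$. By (2.5), $\tau_j$ is the uniform probability measure on the cross-section $\eta=0$ of $\Sigma_j$. Put $\sigma=\sum\sigma_j$ and $\tau=\sum\tau_j$. All these measures are supported in a fixed bounded set.

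By the mean value property in the flat coordinates, the mutual energy of $\sigma_i$ and $\sigma_j$ is exactly $\log\frac1{|y_i-y_j|}$ for $i\ne j$. Also $\mathcal E(\sigma_j)\ge-C$. Hence
$$\sum_{i\ne j}\log\frac1{|y_i-y_j|}\le\mathcal E(\sigma-\tau)+2\int U^\tau d\sigma-\mathcal E(\tau)+CN.\tag{5.3}$$
The measure $M\mu-\tau$ is positive and has mass $L$. So on the bounded set above,
$$U^\tau\le NU^\mu+C,\qquad\text{and}\qquad\mathcal E(\tau)\ge N^2\mathcal E(\mu)-CN.\tag{5.4}$$

It remains to bound $\mathcal E(\sigma-\tau)$. Let $u=U^{\sigma-\tau}$, and let $\mathcal D_j$ be its Dirichlet integral over $\Sigma_j$. By conformal invariance we may compute $\mathcal D_j$ in the flat coordinate.

Suppose $\eta_j\ge0$; the other case is symmetric. Put $h=\max(\eta_j-\delta,0)$, and let $\bar u(\eta)$ be the mean of $u$ over the cross-section at height $\eta$. Let $\mathcal D'$ and $\mathcal D''$ be the Dirichlet integrals over the disjoint rectangles $0<\eta<h$ and $|\eta-\eta_j|<\delta$ in the substrip. Then
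$$|\bar u(h)-\bar u(0)|^2\le\frac h\delta\,\mathcal D',\qquad\Big|\int u\,d\sigma_j-\bar u(h)\Big|^2\le C_0\,\mathcal D''.$$
The first inequality is Cauchy–Schwarz. The second is the trace and Poincaré inequality on a rectangle of fixed shape, and $C_0$ is absolute by scale invariance. Combining them,
$$\Big|\int u\,d(\sigma_j-\tau_j)\Big|^2\le\Big(\frac{|\eta_j|}\delta+C_0\Big)\mathcal D_j .$$

Now $\mathcal E(\sigma-\tau)=\sum_j\int u\,d(\sigma_j-\tau_j)$. The strips are disjoint, so (2.2) gives $\sum_j\mathcal D_j\le2\pi\,\mathcal E(\sigma-\tau)$. Another application of Cauchy–Schwarz yields
$$\mathcal E(\sigma-\tau)\le2\pi\sum_j\Big(\frac{|\eta_j|}\delta+C_0\Big)\le-2N\sum_j\phi(y_j)+CN.\tag{5.5}$$
In the last step we used $2\pi/\delta=2N+2L$ and the boundedness of $\phi$ on the disc.

By superharmonicity, $\int U^\mu d\sigma_j\le U^\mu(y_j)$. Inserting (5.4) and (5.5) into (5.3) gives
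$$H(y)\le N\sum_j\big(-2\phi+2U^\mu+\operatorname{Re}V\big)(y_j)-N^2\mathcal E(\mu)+CN .$$
The function in brackets is the constant $2\ell$. So (2.1) gives (5.2).

**Step 3: integration.** For general $y\in\gamma$, let $y_j'\in\gamma_j$ be the point of the disc $|z|\le\rho$ nearest to $y_j$. Projection onto a convex set does not increase distances, so $|y_i-y_j|\ge|y_i'-y_j'|$. Together with (5.1) and (5.2), this gives
$$H(y)\le N^2E+CN-cN\sum_j\big(|y_j|^d-\rho^d\big)_+ .$$

Flat discs of radius $\delta/2$ have bounded Euclidean diameter. Cauchy's estimate therefore gives $|\Psi_l'|\le CN$ on the midlines. Since $|\eta|=|\phi|$ is bounded in the disc, the part of $\gamma_j$ inside it has length at most $CN$. Integrating $e^{\theta H}\prod_j(1+|y_j|)^d$ now proves the proposition. ∎

## 6. Proof of Theorem 1

**(a)** The upper bound was proved in Section 3. Let $\mathcal M=\max_{|s-t|\le r/N}|Z_N(s)|$, and use the contours of Proposition 5.1. We first show that
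$$\Big|\int_{\Gamma^N} x_1^{k_1}\cdots x_N^{k_N}\,\Phi\,dx\Big|\le e^{CN\log N}\mathcal M\qquad(0\le k_i\le d).\tag{6.1}$$

Let $p_k=\sum_ix_i^k$, so that $p_0=N$. For $p_\lambda=\prod_mp_{\lambda_m}$, call $\sum_m\lambda_m$ its *weight*. The symmetrisation of the monomial in (6.1) is
$$\frac1{N!}\sum_{\varpi\in S_N}\operatorname{sgn}(\varpi)\prod_{\text{cycles }c\text{ of }\varpi}p_{\sum_{i\in c}k_i}.$$
Since $\Phi$ is symmetric, it suffices to bound $\int p_\lambda\Phi\,dx$ when all $\lambda_m\ge1$ and the weight is at most $dN$.

Suppose first that all $\lambda_m\le d-1$. Inserting $p_j$ into the integral amounts to applying $-\frac j{\theta N}\partial_{t_j}$ to $Z_N$. Cauchy's estimates on a polydisc of radius $c/N$ then give the bound $C^N(dN)!\,\mathcal M$.

Otherwise we use the loop equations. For $k\ge1$, the identity $\int\sum_i\partial_{x_i}(x_i^kp_\lambda\Phi)\,dx=0$ says that the following polynomial has integral zero against $\Phi$:
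$$N\theta\Big(p_{k+d-1}+\sum_jt_jp_{k+j-1}\Big)p_\lambda-\Big(\theta\sum_{a+b=k-1}p_ap_b+(1-\theta)k\,p_{k-1}\Big)p_\lambda-\sum_m\lambda_m\,p_{\lambda_m+k-1}\prod_{m'\ne m}p_{\lambda_{m'}}.\tag{6.2}$$
This is valid for all $\theta>0$, because $\Phi$ is absolutely continuous in each variable.

Equation (6.2) expresses $\int p_{k+d-1}p_\lambda\Phi$ through integrals of smaller weight. The absolute values of the coefficients sum to at most $CN^2$. After at most $dN$ such reductions we reach the first case. This proves (6.1).

Next consider the kernel. The divided difference $W'[B]$ vanishes if $|B|>d$. Otherwise it has degree less than $d$ and coefficients $O(N)$. There are at most $(2N)^{2N}$ partitions. So $K^{W'}$ has degree at most $d$ in each variable, and the absolute values of its coefficients sum to at most $e^{CN\log N}$.

Theorem 4.1, (6.1) and Proposition 5.1 now give
$$N!\,(2\pi)^N\le e^{CN\log N}\,\mathcal M\,e^{\theta N^2E(t)}.$$
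This is the lower bound.

**(b)** We use the following estimate [H1, 4.4.5]. If $\psi$ is plurisubharmonic in the unit ball, with $\psi(0)=0$ and $\psi<1$, then $\int_{|z|<1/2}e^{-\psi}$ is bounded by a dimensional constant.

Let $\mathcal A_m$ be the set of $|t|\le m$ for which the error in (a) is at most $mN\log N$, for all $N\ge2$ and $r\in\{1,5\}$. By (a), these sets cover $\mathbb C^{d-1}$.

Cover $\mathcal A_m$ by $O(N^{2d-2})$ balls $B(t,1/N)$ with centres in $\mathcal A_m$. In each, let $t^*$ maximise $|Z_N|$ on the closed ball. Apply the estimate on $B(t^*,4/N)\subset B(t,5/N)$ to
$$\psi=\frac{\log|Z_N|-\log|Z_N(t^*)|}{3mN\log N}.$$
It shows that $\psi\ge-2\log N$ on $B(t,1/N)$, apart from a subset of relative measure $O(N^{-2})$.

Since $E$ is locally Lipschitz, we get $\log|Z_N|\ge-\theta N^2E-C_mN\log^2N$ on $\mathcal A_m$ outside a set of measure $O(N^{-2})$. The Borel–Cantelli lemma and the upper bound give the almost everywhere statement.

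Let $u_N=(\theta N^2)^{-1}\log|Z_N|$. These functions are subharmonic. They are locally uniformly bounded above, as one sees on a fixed contour from $|x_i-x_j|\le(1+|x_i|)(1+|x_j|)$. Such a sequence, if it converges almost everywhere to a finite limit, converges in $L^1_{\rm loc}$ together with its first derivatives [H2, Theorems 3.2.12–13]. This completes (b).

**(c)** Let $m_k=\int z^kd\mu_t$. By (2.4), wherever $E$ is differentiable,
$$m_j=2j\,\partial_{t_j}E\qquad(1\le j\le d-1).\tag{6.3}$$
The joint cumulants of order $n$ of $p_1/N,\dots,p_{d-1}/N$ under $\Phi\,dx/Z_N$ are constant multiples of $N^{-2n}\partial^\alpha\log Z_N$, with $|\alpha|=n$. For $n=1$ they converge in $L^1_{\rm loc}$ to $m_j$, by (6.3) and the convergence of $\nabla u_N$.

For $n\ge2$, fix $v$, take $t$ as in (b), and put $f(s)=Z_N(t+sv)$. By the Poisson–Jensen formula, on any fixed disc,
$$(\log f)^{(n)}(s)=\pm(n-1)!\sum_i(s-s_i)^{-n}+O(N^2),$$
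where the sum runs over $O(N^2)$ zeros. Hence $|(\log f)^{(n)}|^{3/(2n)}$ has integral $O(N^2)$ over the disc. So $N^{-2n}(\log f)^{(n)}\to0$ in measure. By Fubini's theorem and polarisation, all cumulants of order $n\ge2$ tend to zero locally in measure.

This proves (c) for products of $p_1,\dots,p_{d-1}$. Since $Q_t$ is a polynomial, its expansion at infinity gives
$$m_{k+d-1}+\sum_jt_jm_{k+j-1}=\sum_{a+b=k-1}m_am_b .$$
This is the leading order of (6.2), so the general case follows by induction on the weight. ∎

## 7. Proof of Theorem 2 and Corollary 3

### 7.1 Period coordinates

Fix multiplicities $n_1,\dots,n_k$ with sum $2d-2$, of which $2q\ge2$ are odd, including $n_1$. The polynomials $Q=\frac14\prod(z-z_i)^{n_i}$ with distinct $z_i$ form a complex manifold $\mathcal S$ of dimension $k$. There are finitely many such *strata*.

Let $X$ be the compact Riemann surface of $\sqrt Q$, which has genus $q-1$. Let $X^\circ=X\setminus\{\infty_\pm\}$. Locally on $\mathcal S$, consider the following $k-1$ periods of $\sqrt Q\,dz$:

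- the $2q-1$ integrals over a basis of $H_1(X^\circ)$ that includes a large circle;
- the $k-2q$ integrals from $z_1$ to the zeros of even order.

**Lemma 7.1.** These periods define a holomorphic submersion to $\mathbb C^{k-1}$.

*Proof.* A tangent vector $(\dot z_i)$ changes $\sqrt Q\,dz$ by
$$\Omega=-\tfrac12\sum_i\frac{n_i\dot z_i}{z-z_i}\,\sqrt Q\,dz.\tag{7.1}$$
This differential is holomorphic on $X^\circ$, and it determines the tangent vector.

Suppose all its periods vanish. Then $\Omega=df$, where $f$ is odd under the exchange of sheets and vanishes over every $z_i$. Hence $f=O(|z-z_i|^{n_i/2})$ near $z_i$, and $f=O(|z|^{d-1})$ at infinity. So $f/\sqrt Q$ is a bounded entire function of $z$, and is constant. The kernel of the derivative of the period map thus has dimension at most one. ∎

Let $\mathcal B\subset\mathcal S$ be the set where the large circle has period $-2\pi i$ and all periods over closed cycles are imaginary. By Lemma 7.1, $\mathcal B$ is a real-analytic manifold, and
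$$\dim_{\mathbb R}\mathcal B=2k-2-(2q-2)=2q+2(k-2q)\le\sum_i n_i=2d-2.\tag{7.2}$$
Equality holds only if all $n_i\le2$.

Each $Q_t$ lies in the set $\mathcal B$ of its stratum. Indeed, the function equal to $\pm\phi$ on the two sheets over $\mathbb C\setminus J$ extends to a primitive of $\operatorname{Re}(\sqrt Q\,dz)$ on $X^\circ$. Also, $t$ is a polynomial function of $Q_t$, because $V_t'/2$ is the polynomial part of $\sqrt{Q_t}$.

### 7.2 Proof of Theorem 2(a)

Suppose $Q_t$ has a multiple zero on $\{\phi=0\}$. Then either some $n_i\ge3$, or the period from $z_1$ to some double zero is imaginary. By (7.2) and Lemma 7.1, such $Q_t$ lie in a countable union of manifolds of dimension at most $2d-3$. The corresponding $t$ form a set of Hausdorff dimension at most $2d-3$.

It remains to show that $t$ is regular when all zeros of $Q_t$ on $\{\phi=0\}$ are simple. Let $G$ be a *gap*, meaning the closure of a component of $\Gamma_0\setminus J$. Each point of $G$ has a neighbourhood $\mathcal U$ such that $\mathcal U\cap\{\phi>0\}$ is connected and has $G\cap\mathcal U$ in its closure. There are three cases:

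- If $\phi>0$ at the point, this is clear.
- If $\phi=0$ at a point off $J$, then $\nabla\phi\ne0$ there.
- At an endpoint of $J$, (2.5) gives $\phi=\operatorname{Re}w^{3/2}$ in a local coordinate $w$ with $J=\{w\le0\}$. Then $G$ lies in the sector $|\arg w|\le\pi/3$.

By connectedness, $G$ lies in the closure of one component of $\{\phi>0\}$. Replace $G$ by a simple arc inside that component, with the same ends.

Different gaps give different components, because a vertical line from Lemma 2.4 through an intermediate cut separates them. The new contour is therefore simple, and $t$ is regular. ∎

### 7.3 Proof of Theorem 2(b)

**Step 1: $Q_t$ is locally Lipschitz.** By Theorem 1(b), $\Delta E\le0$ in the sense of distributions. By Lemma 2.3, the Hessian of $E$ is locally bounded below. A positive semidefinite matrix of measures whose trace has bounded density has bounded entries. So the Hessian is locally bounded, and $E\in C^{1,1}_{\rm loc}$.

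Thus (6.3) holds everywhere, and $m_1,\dots,m_{d-1}$ are locally Lipschitz. The same is then true of
$$Q_t(z)=\tfrac14V_t'(z)^2-\int\frac{V_t'(z)-V_t'(x)}{z-x}\,d\mu_t(x).$$

**Step 2: the derivative almost everywhere.** Let $X_t$ be the surface of $\sqrt{Q_t}$. For every $t$ and $v$, there is a unique meromorphic differential $\Omega_v$ on $X_t$ such that:

- it is holomorphic on $X_t^\circ$;
- $\Omega_v\mp\frac12dv$ is holomorphic at $\infty_\pm$;
- all its periods are imaginary.

By uniqueness it is odd. So $\Omega_v=P_v^t\,dz/\sqrt{Q_t}$ for a polynomial $P_v^t$ of degree at most $2d-3$.

Almost every $t$ is a point of differentiability of $Q$, and also a density point of the set of parameters whose polynomials lie in the stratum of $Q_t$. At such a point, the real directional derivative $D_vQ_t$ is tangent to $\mathcal B$. By (7.1), $D_v\sqrt{Q_t}\,dz$ has the three properties above. Hence $D_vQ_t=2P_v^t$ almost everywhere.

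**Step 3: $P_v^t$ is continuous in $t$.** Let $t_n\to t$, and suppose first that $P_v^{t_n}\to P$. Fix a large $\rho$.

The function $\operatorname{Re}\int\Omega_v$ is single-valued and harmonic on $X_{t_n}^\circ$. Green's formula therefore expresses
$$\int_{|z|<\rho}\frac{|P_v^{t_n}|^2}{|Q_{t_n}|}\,dA$$
as a boundary integral over $|z|=\rho$. Additive constants drop out because $\Omega_v$ has no residues, so this integral is bounded in $n$.

By Fatou's lemma, $P\,dz/\sqrt{Q_t}$ is locally square integrable. It thus has no poles on $X_t^\circ$. Any cycle on $X_t^\circ$ can be moved off the zeros of $Q_t$, and then lifts to $X_{t_n}$ for large $n$. So the periods of the limit are imaginary. The conditions at infinity also pass to the limit, and hence $P=P_v^t$.

If instead $\|P_v^{t_n}\|\to\infty$, divide by the norm and apply the same argument to a convergent subsequence. This produces a nonzero holomorphic differential on $X_t$ with imaginary periods, which is impossible.

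A locally Lipschitz map whose derivative agrees almost everywhere with a continuous function is $C^1$. So $Q_t$ is $C^1$. The moments $m_j$ are then $C^1$, and $E$ is $C^2$ by (6.3). ∎

### 7.4 Proof of Theorem 2(c)

By (6.3), $D_vE=-\operatorname{Re}\frac1{2\pi i}\oint v\sqrt Q\,dz$. Therefore
$$-\Delta_sE(t+sv)\big|_{s=0}=\operatorname{Re}\frac1{2\pi i}\oint v\,(\Omega_v+i\Omega_{iv}).\tag{7.3}$$
The poles of $\Omega_v$ and $i\Omega_{iv}$ cancel. So $\Omega_v+i\Omega_{iv}=g^v\,dz$ is holomorphic on $X_t$.

The function $f=\operatorname{Re}\int\Omega_v-i\operatorname{Re}\int\Omega_{iv}$ is single-valued on $X_t^\circ$. It equals $\pm v/2+O(1)$ at $\infty_\pm$, and $\bar\partial f=\frac12\overline{g^v\,dz}$. For any holomorphic differential $g\,dz$, Stokes' theorem applied to $fg\,dz$ on both sheets gives
$$\frac1{2\pi i}\oint v\,g\,dz=\frac1\pi\int_{\mathbb C}g\,\overline{g^v}\,dA .$$
Hence (7.3) equals $\|g^v\|^2$, and Parseval's identity gives (1.1).

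A nonzero $g=P/\sqrt{R_t}$ with $\deg P\le q-2$ behaves like a nonzero multiple of $z^{-j}$ at infinity, for some $2\le j\le q\le d-1$. It pairs nontrivially with $v=z^{j-1}$. So the $q-1$ linear forms in (1.1) are independent, and the rank is $q-1$. ∎

### 7.5 Proof of Corollary 3

The Poincaré–Lelong formula states that $[Z_N=0]=\frac i\pi\partial\bar\partial\log|Z_N|$. The convergence then follows from Theorem 1(b), and the description of the limit from Theorem 2. By Fubini's theorem, the same argument applies on almost every complex line of a given direction. This justifies the cubic example in Section 1.3, where all lines $t_2=\text{const}$ are equivalent by translation.

The set $\{q\ge2\}=\{\Delta E<0\}$ is open. Each of its nonempty open subsets contains a zero of $Z_N$ for all large $N$. So for each $m$, the open set
$$\bigcup_{N\ge m}\{N^{-2}\log|Z_N|<-m\}$$
is dense in $\{q\ge2\}$. Baire's theorem gives the last assertion. ∎
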